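\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\SL}{\mathrm{SL}_2({\mathbb C})}
\newcommand{\CLE}{\mathrm{CLE}_4}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{{\epsilon}}
\newcommand{\ol}{\overline}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Dimers with general boundary conditions]{Conformal invariance of dimers and double-dimer loops with general boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study uniform dimer covers of simply connected subgraphs of $\eps\Z^2$ whose boundary has no special local structure. The boundary is a quasicircle of bounded turning, along which the height function stays within a bounded distance of a smooth limit shape without frozen regions. We prove that the height correlations converge to those of the Gaussian free field in the complex structure predicted by Kenyon and Okounkov. We also prove that the homotopy classes of the double-dimer loops converge to those of nested $\CLE$ in that structure.

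In particular both limits are conformally invariant when the boundary heights are bounded, for example on unions of $2\times2$ blocks. The inverse Kasteleyn matrix need not converge in this generality; we determine its limits up to a holomorphic gauge.
\end{abstract}

\maketitle

\section{Introduction}

A {\bf dimer cover} of a graph is a perfect matching of its vertices. Two independent uniform covers, drawn together, form disjoint loops and doubled edges; this is the {\bf double-dimer model}. On $\Z^2$ a cover is encoded by its {\bf height function}, and the loops are the contours of the difference of two heights.

Kenyon proved that in Temperleyan domains the height converges to the Gaussian free field \cite{K.ci,K.gff}, and that the homotopy classes of the loops have a conformally invariant limit \cite{K.loops}. The latter was identified with nested $\CLE$ in \cite{Dub,BC,BW}. Convergence of the loops as curves has recently been obtained in the Temperleyan half-plane \cite{OAI} and in the Aztec diamond \cite{Li}. For general boundary conditions the height has a limit shape \cite{CKP}. Kenyon and Okounkov \cite{KO} predicted that its fluctuations are a free field for a complex structure determined by that shape.

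The cases of this prediction known to us all rely on a boundary of special form. These include piecewise Temperleyan and hedgehog domains \cite{R1,R2}, boundaries built from T-graphs \cite{K.honeycomb,BLR,Las}, and polygons with sides in lattice directions \cite{Pet,Huang}. The obstacle, pointed out in \cite{K.loops}, is the inverse Kasteleyn matrix $K^{-1}$. It is sensitive to the microscopic shape of the boundary, and already for unions of $2\times 2$ blocks it has no single limit in general; see \cite{CD}. Chelkak, Laslier and Russkikh \cite{CLR} showed that convergence of $K^{-1}$ can be replaced by two a priori estimates: a bound on $K^{-1}$ in the bulk, and decay of the height correlations at the boundary.

We prove such estimates for every microscopic boundary which follows a smooth liquid limit shape to within a bounded error. This gives the Kenyon--Okounkov prediction for these domains (Theorem \ref{GFF}) and the $\CLE$ limit for their loops (Theorem \ref{loops}). The exact hypotheses are in Section \ref{setup}.

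The main new step is a Harnack inequality for the columns of $K^{-1}$ which holds up to the boundary. A column defines a map $X$ to the plane. Counting sign changes shows that the argument of $X$ along the boundary is governed by the boundary height. Consequently $\arg X$ varies by a bounded amount along each level curve of $|X|$, and a length--area argument turns this into control of $|X|$ (Section \ref{level}). We never find a boundary condition for a single column. The product of a column and a row, however, satisfies a Dirichlet condition in the limit (Section \ref{boundary}), and this determines $K^{-1}$ up to gauge (Section \ref{limitK}).

Several tools are borrowed. The map $X$ is a t-holomorphic function in the sense of \cite{CLR}, and at slope zero it is the square tiling of \cite{BSST}. The sign count is of the kind used for Tutte embeddings and T-graphs \cite{GGT,KS}. Oscillating reference solutions appear in \cite{K.honeycomb}, and unipotent connections in \cite{K.loops,Dub}.

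We do not treat frozen regions. Heights converge in the sense of correlation functions, and loops in the sense of homotopy classes; we do not prove convergence as curves.

\section{Dimer model}

\subsection{Kasteleyn matrix and height function}

Let $\partial$ be a simple cycle in $\Z^2\subset\C$ and $U$ the closed polygon it bounds. Let $\G$ be the graph induced on $U\cap\Z^2$. We assume that its edges lie in $U$ and that it has a dimer cover. A vertex $v=(m,n)$ is black if $m+n$ is even, and white otherwise. Put $\eta_v=1$ for $n$ even and $\eta_v=i$ for $n$ odd. For adjacent vertices $w$ (white) and $b$ (black) let
$$K(w,b)=\eta_w(b-w)\eta_b\in\{1,-1\}.$$
The product of these signs around a face is $-1$, so $K$ is a {\bf Kasteleyn matrix}. By \cite{K.local}, distinct edges $w_1b_1,\dots,w_kb_k$ are all dimers with probability
\be\label{det}
\det\big(K(w_i,b_i)K^{-1}(b_i,w_j)\big)_{i,j\le k}.
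\ee

The height function $h$ lives on faces. Going counterclockwise around a black vertex, or clockwise around a white one, it drops by $3/4$ across a dimer and rises by $1/4$ across any other edge. Its values just outside $\partial$ are deterministic.

Orient $\partial$ counterclockwise. For an arc of $\partial$, let $\tau_\bullet$ and $\tau_\circ$ be the sums of its turning angles at black and at white vertices. A vertex with turning angle $\tau$ has $1+2\tau/\pi$ lattice edges leaving $U$. So the change of height along the arc is
\be\label{turn}
\Delta h=(\tau_\bullet-\tau_\circ)/2\pi+O(1).
\ee

\subsection{Double-dimer model}

Mark faces $\lambda_1,\dots,\lambda_n$. The {\bf lamination} of a double-dimer configuration is the isotopy class, in the complement of the marked points, of the family of loops which surround at least two of them.

Join each $\lambda_j$ to the outer face by a dual path $\gamma_j$, oriented towards $\lambda_j$, with the paths disjoint. These are the {\bf zippers}. For an edge $e=wb$ crossed by a zipper, let $s(e)=1$ if the crossing is from the right of $w\to b$ to its left, and $s(e)=-1$ otherwise. Let $N=(N_1,\dots,N_n)$ be $2\times2$ complex matrices with $N_j^2=0$. Parallel transport $I+s(e)N_j$ on the edges of $\gamma_j$ defines a flat $\SL$-connection, with unipotent monodromy around each marked point. For a lamination $\Gamma$, let $f_\Gamma(N)$ be the product over its loops of half the trace of the monodromy. Kenyon's formula \cite{K.loops} gives
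\be\label{tau}
\sum_\Gamma\Pr(\Gamma)f_\Gamma(N)=\det(I+A).
\ee
Here $A$ is indexed by the zipper edges, and its $2\times2$ blocks are
$$A(e,e')=s(e)K(w,b)K^{-1}(b,w')N_j\qquad(e=wb\in\gamma_j,\ e'=w'b').$$

We use the following known results.

\begin{theorem}[\cite{BC,Dub,BW}]\label{known}
{\rm(i)} For each lamination $\Gamma$ there are a compact set of tuples $N$ and a constant $C_\Gamma$ with this property: for every finite sum $f=\sum p_{\Gamma'}f_{\Gamma'}$, the coefficient $|p_\Gamma|$ is at most $C_\Gamma$ times the maximum of $|f|$ on that set.

{\rm(ii)} For Temperleyan approximations of a simply connected domain, $\Pr(\Gamma)$ converges to the probability of $\Gamma$ for nested $\CLE$ in that domain.
\end{theorem}

\section{Scaling limit}\label{setup}

\subsection{Limit shapes and boundary conditions}

Let $\Omega$ be a Jordan domain. Let $S$ be a smooth complex function on a simply connected neighborhood of $\ol\Omega$ such that
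\be\label{burgers}
\sinh S_x+i\sinh S_y=0,\qquad |\Im S_x|+|\Im S_y|<\pi/2 .
\ee
We call $\hh=\Im S/\pi$ a {\bf liquid limit shape}. Equation \eqref{burgers} is the complex Burgers form \cite{KO} of the Euler--Lagrange equation of \cite{CKP}, and the inequality says that the slope is nowhere extremal. The {\bf Kenyon--Okounkov complex structure} is the one in which
$$\cosh S_y\,dx+i\cosh S_x\,dy$$
has type $(1,0)$. Let $\phi\colon\Omega\to\H$ be a conformal map for this structure. When $S=0$ it is an ordinary Riemann map.

Let $\G=\G_\eps$ be graphs as above such that the curves $\eps\partial$ converge to $\partial\Omega$ as $\eps\to0$. We assume that for a constant $M$ independent of $\eps$:
\begin{itemize}
\item[(B1)] Any two points $p,q\in\partial$ bound an arc of $\partial$ of diameter at most $M|p-q|$.
\item[(B2)] Every arc of $\partial$, from $p$ to $q$ say, satisfies
$$|\tau_\bullet+\tau_\circ|\le M,\qquad \big|\Delta h-\eps^{-1}\big(\hh(\eps q)-\hh(\eps p)\big)\big|\le M.$$
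\item[(B3)] Every edge of $\G$ belongs to some dimer cover.
\end{itemize}
The last condition asks that forced dimers and unusable edges have been removed. The usual approximations of a smooth domain by $2\times2$ blocks satisfy all three conditions with $S=0$. So do Temperleyan squares.

\subsection{Results}

Fix distinct points $\lambda_1,\dots,\lambda_n\in\Omega$, and identify $\lambda_j$ with the face of $\G$ nearest to $\lambda_j/\eps$.

\begin{theorem}\label{GFF}
Under {\rm(B1)--(B3)},
$$\lim_{\eps\to0}\E\prod_{j=1}^n\big(h(\lambda_j)-\E h(\lambda_j)\big)=\sum_{\text{pairings}}\ \prod_{\{j,k\}}\frac1{2\pi^2}\log\left|\frac{\phi(\lambda_j)-\ol{\phi(\lambda_k)}}{\phi(\lambda_j)-\phi(\lambda_k)}\right| .$$
These are the correlations of $\pi^{-1/2}$ times the Dirichlet Gaussian free field on $\H$, pulled back by $\phi$.
\end{theorem}

\begin{theorem}\label{loops}
Under {\rm(B1)--(B3)}, the law of the double-dimer lamination converges in total variation to the law of the lamination of $\phi^{-1}(\mathcal L)$, where $\mathcal L$ is nested $\CLE$ in $\H$.
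\end{theorem}

\subsection{Conventions}

We measure distances in lattice units and put $d(x)=1+\operatorname{dist}(x,\partial)$. Constants $c,C$ are positive and depend only on $M,\Omega,S$ and the marked points. By (B1), $U$ is a quasidisk with uniform constants, so the following hold \cite{GH}.
\begin{itemize}
\item[(Q1)] Each ball $B(p,r)$ with $p\in\partial$ and $r\le\operatorname{diam}U$ contains a point of $U$ with $d\ge cr$. We call such a point {\bf deep}.
\item[(Q2)] Points $x,y\in U$ are joined by a curve in $U$ of length at most $C|x-y|$, along which $d$ is at least $c$ times the length to the nearer end.
\item[(Q3)] Points of $U$ outside $B(p,Cr)$ are joined in $U\setminus B(p,r)$.
\item[(Q4)] A cross-cut of diameter $s$ cuts off a piece of diameter at most $Cs$.
\end{itemize}

By (B3), removing any one black and one white vertex from $\G$ leaves a graph with a dimer cover \cite[Theorem 4.1.1]{LP}. Hence for generic positive edge weights no entry of $K^{-1}$ vanishes. We give the edges generic weights within $\eps^3$ of $1$, so close to $1$ that the law of the cover changes by at most $e^{-1/\eps}$ in total variation. This affects neither theorem. From now on $K$ includes these weights, and \emph{all entries of $K^{-1}$ are nonzero}.

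\section{Discrete analyticity}\label{analytic}

\subsection{Cells}

We use reference functions $E$ on black vertices and $E^*$ on white vertices of the form
\be\label{wkb}
\begin{aligned}
\eta_bE(b)&=a(\eps b)\,e^{S(\eps b)/\eps}\,(1+O(\eps)),\\
\eta_wE^*(w)&=a^*(\eps w)\,e^{-S(\eps w)/\eps}\,(1+O(\eps)),
\end{aligned}
\ee
where $a,a^*$ are smooth and nowhere zero.

Fix a white vertex $w$, with neighbors $b_1,\dots,b_4$ in counterclockwise order starting from the east, and put $n_j=K(w,b_j)E(b_j)$. Up to a common factor and errors $O(\eps)$, the $n_j$ are
$$e^{S_x},\quad ie^{S_y},\quad -e^{-S_x},\quad -ie^{-S_y}.$$
By \eqref{burgers} these four numbers sum to zero, and each is turned from the previous one by an angle in $(0,\pi)$. So they are the sides of a convex quadrilateral. In particular $\cosh S_x$ and $i\cosh S_y$ are independent over $\R$, as the definition of the complex structure requires.

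Let $F$ be a real function on black vertices. For each face $f$ of $\Z^2$ there is a unique complex number $X(f)$ such that
$$F(b)=\Re\big(E(b)X(f)\big)\quad\text{for both black corners $b$ of $f$}.$$
The {\bf cell} of a vertex is the unit square centered on it. Its corners are centers of faces, and we extend $X$ bilinearly to it. A black cell is mapped into the line $\Re(E(b)X)=F(b)$.

\begin{lemma}\label{cell}
Suppose $KE(w)=KF(w)=0$. Then either $X$ is constant on the cell of $w$, or it maps the cell homeomorphically onto a convex quadrilateral, preserving orientation. The angles of this quadrilateral are bounded away from $0$ and $\pi$, and its sides are comparable.
\end{lemma}

\begin{proof}
Let $X_{jk}$ be the value at the face containing $w,b_j,b_k$. The side facing $b_j$ is parallel to $i\ol{n_j}$. Moreover
\be\label{diag}
\Re\big((n_1+n_2)(X_{12}-X_{34})\big)=KF(w)-\Re\big(KE(w)X_{34}\big)=0,
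\ee
and similarly for the other diagonal. Thus all sides and diagonals have prescribed directions, and the three directions prescribed for any three vertices are distinct. So the quadrilateral is determined up to translation and real scaling, has no three collinear vertices, and depends continuously on the slope. At slope zero the map is a similarity onto a square. The lemma follows because the set of allowed slopes is connected and $\nabla S$ ranges over a compact set.
\end{proof}

Everything here and below has a counterpart with the colors exchanged. A real function $G$ on white vertices defines $Y$ by $G(w)=\Re(E^*(w)Y(f))$, and its equation is $K^TG=0$.

\begin{lemma}\label{ref}
There are $E,E^*$ of the form \eqref{wkb} with $KE=0$ and $K^TE^*=0$ in $\eps^{-1}\Omega'$, for some neighborhood $\Omega'$ of $\ol\Omega$.
\end{lemma}

\begin{proof}
For smooth $a$, Taylor expansion and \eqref{burgers} give
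$$\sum_{b\sim w}(b-w)a(\eps b)e^{S(\eps b)/\eps}=e^{S(\eps w)/\eps}\big(\eps(L+g)a+\eps^2L'a+O(\eps^3)\big).$$
Here $g$ is smooth, $L'$ is a differential operator, and $L=2\cosh S_x\,\partial_x+2i\cosh S_y\,\partial_y$ is a Cauchy--Riemann operator for our complex structure. On a slightly smaller neighborhood we can solve $L\psi=-g$. With $a_0=e^\psi$ we can then solve $(L+g)a_1=-L'a_0$. The amplitude $a_0+\eps a_1$ gives a function $E_0$ with $KE_0=O(\eps^3|E_0|)$. Construct $E_0^*$ in the same way.

Let $G$ be real and supported in $\eps^{-1}\Omega'$, and define $Y$ using $E_0^*$. By the counterpart of \eqref{diag}, on the cell of a black vertex $b$ we have
$$|DY|^2\le C\det DY+Ce^{2\Re S/\eps}|K^TG(b)|^2+C\eps^6\max|Y|^2 .$$
On a white cell $\det DY=0$, and $|DY|$ is controlled by the neighboring black cells. Since $\int\det DY=0$, the Poincar\'e inequality yields
$$\|e^{\Re S/\eps}G\|_2\le C\eps^{-1}\|e^{\Re S/\eps}K^TG\|_2 .$$
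By duality the equation $KE_1=-KE_0$ has a solution in $\eps^{-1}\Omega'$ with
$$\|e^{-\Re S/\eps}E_1\|_2\le C\eps^{-1}\cdot\eps^3\cdot\eps^{-1}=C\eps .$$
Take $E=E_0+E_1$, and correct $E_0^*$ likewise.
\end{proof}

We fix these functions.

\subsection{Closed forms}

Orient the dual of the edge $wb$ from the right of $w\to b$ to its left. If $KF=0$ and $K^TG=0$, then $K(w,b)F(b)G(w)$ is a closed form on dual edges. In particular
$$\omega=iK(w,b)E(b)E^*(w),\qquad \omega'=iK(w,b)E(b)\ol{E^*(w)}$$
are closed and bounded.

By \eqref{wkb}, $\eps\int\omega$ converges to a function $z$ with
$$dz=aa^*(\cosh S_y\,dx+i\cosh S_x\,dy).$$
Thus $z$ is a local holomorphic coordinate on $\Omega$. The form $\omega'$ oscillates: translation by $(1,1)$ multiplies it by $-e^{2i\Im(S_x+S_y)}+O(\eps)$, which is bounded away from $1$. So its averages over large boxes tend to zero. Its primitive is Lipschitz, and therefore changes by $o(r)$ over a distance $r\to\infty$. Hence the sum of $\omega'$ against an equicontinuous function, along a path of length $O(r)$, is $o(r)$.

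For real solutions $F,G$ let $u$ be a primitive of $K(w,b)F(b)G(w)$. Evaluating $X$ and $Y$ at either face adjacent to $wb$, we have
\be\label{forms}
du=\tfrac12\Im\big(XY\omega+X\ol Y\omega'\big),\qquad iK(w,b)F(b)E^*(w)=\tfrac12\big(X\omega-\ol{X\omega'}\big).
\ee

\begin{lemma}\label{compact}
Let $F,G$ be real solutions in balls of radius $r\to\infty$, with $|X|,|Y|\le C$. Rescale the balls to unit size. Along a subsequence, $X$ and $Y$ converge locally uniformly to holomorphic functions of $z=\lim r^{-1}\int\omega$, and $u/r$ converges up to constants to $\frac12\Im\int XY\,dz$.
\end{lemma}

\begin{proof}
On white cells $|DX|^2\le C\det DX$. On a black cell $\det DX=0$, and $|DX|$ is controlled by the adjacent white cells. Integrating $\det DX$ by parts against a cutoff gives, for every constant $X_0$ and every $\rho\ge C$,
$$\int_{B_\rho}|DX|^2\le C\rho^{-2}\int_{B_{2\rho}\setminus B_\rho}|X-X_0|^2 .$$
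By the Poincar\'e inequality the right side can be replaced by $C\int_{B_{2\rho}\setminus B_\rho}|DX|^2$. Hole-filling now gives power decay of the energy, and so a uniform H\"older bound. The second form in \eqref{forms} is closed, so any limit satisfies $\oint X\,dz=0$ and is holomorphic. The same holds for $Y$. The first identity in \eqref{forms} gives the limit of $u$.
\end{proof}

\section{Conformal invariance}

For a white vertex $w'$, let $X_{w'}$ be the map associated with $F=K^{-1}(\cdot,w')$, extended by zero outside $\G$. We call $w'$ its {\bf source}. Define $Y_{b'}$ from $G=K^{-1}(b',\cdot)$ in the same way. For faces $x,y$ there are unique complex numbers $f_\pm(x,y)$ such that, for the black corners $b$ of $x$ and the white corners $w$ of $y$,
\be\label{fpm}
K^{-1}(b,w)=\frac\eps\pi\Re\Big(E(b)E^*(w)f_+(x,y)+E(b)\ol{E^*(w)}f_-(x,y)\Big).
\ee

The next two lemmas are proved in Sections \ref{level}--\ref{limitK}. We write $\phi'=d\phi/dz$.

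\begin{lemma}\label{Klimit}
Every sequence $\eps\to0$ has a subsequence along which $f_\pm$ converge, locally uniformly off the diagonal of $\Omega\times\Omega$, to
$$f_+(x,y)=\frac{\Lambda(x)}{\Lambda(y)}\,\frac{\phi'(y)}{\phi(x)-\phi(y)},\qquad f_-(x,y)=\frac{\Lambda(x)}{\ol{\Lambda(y)}}\,\frac{\ol{\phi'(y)}}{\phi(x)-\ol{\phi(y)}} .$$
Here $\Lambda$ is a nowhere zero holomorphic function, which may depend on the subsequence.
\end{lemma}

\begin{lemma}\label{decay}
There is $\beta\in(0,1)$ with the following property. Let $p\in\partial$, let $r\ge C$, and let $x_0$ be a deep face of $B(p,r)$. Let $F=K^{-1}(\cdot,w')$ and $G=K^{-1}(b',\cdot)$, with both sources at distance at least $Cr$ from $p$. Normalize $u$ to be zero on the outer face. Then for faces $x$ and edges $wb$ in $B(p,r/2)$,
$$|u(x)|\le Cr\Big(\frac{d(x)}r\Big)^{\beta}|XY|(x_0),\qquad |F(b)G(w)|\le C\Big(\frac{d(b)}r\Big)^{\beta-1}|XY|(x_0).$$
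\end{lemma}

\noindent{\bf Proof of Theorems \ref{GFF} and \ref{loops}.}
Choose zippers of length $O(1/\eps)$, at mutual distance at least $c/\eps$, which follow fixed disjoint arcs from $\partial\Omega$ to the $\lambda_j$. By (Q2) we may modify them near the boundary so that the $k$th edge of each has $d\ge ck$. Put $m(e)=\eps(\eps d(e))^{\beta-1}$. The sum of $m(e)$ over a zipper is bounded, and the edges with $d(e)\le\delta/\eps$ contribute $O(\delta^\beta)$.

\emph{A bound on $K^{-1}$ between zippers.} For $e=wb\in\gamma_j$ put
$$\alpha(e)=\max_{w'}\frac{|K^{-1}(b,w')|}{|X_{w'}(\lambda_j)|},\qquad \alpha^*(e)=\max_{b'}\frac{|K^{-1}(b',w)|}{|Y_{b'}(\lambda_j)|},$$
where $w',b'$ range over vertices within distance $2$ of the other zippers. Apply Lemma \ref{decay} to the two maximizers, using the Harnack inequality (Lemma \ref{harnack}) on the part of $\gamma_j$ away from $\partial$. This gives $\eps\,\alpha(e)\alpha^*(e)\le Cm(e)$.

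Now let $e'=w'b'\in\gamma_k$ with $k\ne j$, and let $b''$ range over the two black corners of $\lambda_j$. Then
$$|X_{w'}(\lambda_j)|\le C\max_{b''}\frac{|K^{-1}(b'',w')|}{|E(b'')|}\le C\alpha^*(e')\max_{b''}\frac{|Y_{b''}(\lambda_k)|}{|E(b'')|}\le C\eps\,\alpha^*(e'),$$
because $f_\pm(\lambda_j,\lambda_k)$ are bounded. Hence
\be\label{major}
|K^{-1}(b,w')|\le C\eps\,\alpha(e)\alpha^*(e').
\ee

\emph{Cyclic sums.} Let $j_1,\dots,j_k$ be a cyclic sequence in which consecutive indices differ, and set
$$J(j_1,\dots,j_k)=\sum_{e_l=w_lb_l\in\gamma_{j_l}}\ \prod_{l=1}^k s(e_l)K(w_l,b_l)K^{-1}(b_l,w_{l+1}).$$
By \eqref{major} each term is at most $C^k\prod m(e_l)$ in absolute value. So the terms containing an edge near $\partial$ are uniformly negligible.

In the remaining terms substitute \eqref{fpm}. The edge $e_l$ then carries one of the factors $-i\omega$, $-i\omega'$ or their conjugates. Terms containing $\omega'$ vanish in the limit, and in the others $\Lambda$ cancels. Let $\Gamma_j$ be the path from $\ol{\phi(\lambda_j)}$ to $\phi(\lambda_j)$ formed by the image of the $j$th arc and its reflection. We obtain
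\be\label{cyclic}
\lim_{\eps\to0}J(j_1,\dots,j_k)=\frac1{(2\pi i)^k}\int_{\Gamma_{j_1}}\!\!\cdots\int_{\Gamma_{j_k}}\prod_{l=1}^k\frac{dt_l}{t_l-t_{l+1}} .
\ee
The right side does not depend on the subsequence, so the full limit exists.

\emph{Heights.} Up to a deterministic constant and a sign common to all $j$, $h(\lambda_j)$ is the sum of $s(e)$ over the dimers on $\gamma_j$. By \eqref{det}, the centered moment is a sum of determinants with zero diagonal. Expand these in cycles and apply \eqref{cyclic}. Up to the sign $(-1)^n$, the limit is
$$\frac1{(2\pi i)^n}\int_{\Gamma_1}\!\!\cdots\int_{\Gamma_n}\det\Big(\frac{1_{j\ne k}}{t_j-t_k}\Big)\,dt_1\cdots dt_n .$$
This determinant is the sum over pairings of $\prod(t_j-t_k)^{-2}$ \cite{K.gff}. Integrating gives Theorem \ref{GFF}.

\emph{Loops.} Since $N_j^2=0$ and $\Tr N_j=0$, the blocks of $A$ between two edges of the same zipper contribute to no trace $\Tr A^k$. We can therefore delete them without changing \eqref{tau}. Each $\Tr A^k$ is a sum of terms $\Tr(N_{j_1}\cdots N_{j_k})J(j_1,\dots,j_k)$, so it converges.

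By \eqref{major} and Hadamard's inequality, the part of $\det(I+A)$ of degree $k$ in $N$ is at most $(C\|N\|)^kk^{k/2}/k!$. Thus \eqref{tau} converges locally uniformly in $N$. Its limit depends only on the points $\phi(\lambda_j)$ and the homotopy classes of the arcs.

The same limit is obtained for Temperleyan squares, with marked points and arcs having the same images in $\H$. Apply Theorem \ref{known}(i) to the difference of the two functions \eqref{tau}, and then Theorem \ref{known}(ii). This shows that each $\Pr(\Gamma)$ converges to its $\CLE$ value. These values sum to $1$, so the convergence holds in total variation.
\hfill$\square$

\section{Level curves}\label{level}

In this section $F=K^{-1}(\cdot,w')$ for an arbitrary white vertex $w'$, and $X=X_{w'}$ is restricted to $U$. We redefine $X$ inside the cell of the source. If $w'\notin\partial$, we extend it radially from the boundary of the cell, with $X(w')=0$. If $w'\in\partial$, we extend it by a retraction onto the part of the boundary of the cell which lies in $U$.

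\subsection{Sign changes}

\begin{lemma}\label{signs}
If $w'\in\partial$ then $X$ has no zero in $U$. Otherwise its only zero is $w'$, which has index $-1$. Along every arc of $\partial$, the change of $\arg X$ is at most $C$ in absolute value.
\end{lemma}

\begin{proof}
At a white vertex $w$ consider the nonzero numbers $T_b=K(w,b)F(b)$, for $b$ adjacent to $w$ in $\G$. Let $c(w)$ be the number of faces of $\G$ at $w$ whose two black corners give opposite signs. For $w\ne w'$ the $T_b$ sum to zero. So $c(w)$ is even and at least $2$ if $w\notin\partial$, and $c(w)\ge1$ if $w\in\partial$. At $w'$ the $T_b$ are edge probabilities, so $c(w')=0$.

By the Kasteleyn condition, each face has a sign change at exactly one of its two white corners. Half of the interior vertices and half of the boundary vertices are white. Counting faces by Pick's formula therefore gives
\be\label{count}
\sum_{w\notin\partial}(c(w)-2)+\sum_{w\in\partial}(c(w)-1)=-1 .
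\ee
The source contributes $-2$ or $-1$. So every other interior white vertex has $c=2$, and every other boundary one has $c=1$, except for at most one with $c=2$.

On the cell of $b$, the map $X$ takes values in the open half-plane with inner normal $\operatorname{sgn}(F(b))\ol{E(b)}$. Let $\Phi(b)=\Im S(\eps b)/\eps+O(1)$ be the lift of $\arg(\eta_bE(b))$ given by \eqref{wkb}. Pass from $b$ to the next neighbor $\tilde b$ of $w$ in clockwise order, through their common face. The normal, lifted to stay within $\pi/2$ of $\arg X$, turns by
\be\label{step}
\frac\pi2-\big(\Phi(\tilde b)-\Phi(b)\big)-\pi\,1_{\{T_bT_{\tilde b}<0\}} .
\ee
Thus the index of $X$ around the cell of a white vertex of degree four is half the cyclic number of sign changes, minus one. It is $-1$ at an interior source. It is $0$ at every other vertex of degree four, since by \eqref{count} the signs never alternate. By Lemma \ref{cell} these other cells contain no zero.

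At a vertex $w\ne w'$ of smaller degree, one side of the convex quadrilateral lies on a line through $0$. So the part of its cell in $U$ contains no zero either. Black cells contain none because $F\ne0$.

Finally let $w\in\partial$ have turning angle $\tau(w)$. It has $2-2\tau(w)/\pi$ faces in $\G$. Sum \eqref{step} over them, from the preceding vertex of $\partial$ to the following one. The result is $-\tau(w)-\Delta\Phi-\pi(c(w)-1)$. Along an arc of $\partial$, the change of $\arg X$ is therefore $-\tau_\circ-\Delta\Phi+O(1)$. This is bounded by \eqref{turn} and (B2).
\end{proof}

For $Y$ the corresponding change is $-\tau_\bullet+\Delta\Phi+O(1)$, which is also bounded.

For all but finitely many $t>0$, the set $\{|X|=t\}$ consists of disjoint simple loops and cross-cuts which avoid the centers of faces. We call them {\bf level curves}.

\begin{lemma}\label{var}
The total variation of $\arg X$ along any level curve is at most $C$. A closed level curve meets or surrounds the cell of the source.
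\end{lemma}

\begin{proof}
Orient the curve with the larger values of $|X|$ on its right. In black cells $X$ is constant along the curve. In white cells other than the source, $\arg X$ increases strictly, by Lemma \ref{cell}. The source cell contributes a bounded variation. So it suffices to bound the net change of $\arg X$.

Close a cross-cut by an arc of $\partial$. By Lemma \ref{signs}, $X$ winds at most once along the resulting simple closed curve, and the arc contributes at most $C$. A loop is treated in the same way. If a loop neither meets nor surrounds the source cell, its net change is zero, which is impossible.
\end{proof}

\subsection{Length and area}

\begin{lemma}\label{area}
There is $s_0$ such that the following holds for $s\ge s_0$ and $\kappa\ge1$. The set of values $\log t$ for which some level curve $\{|X|=t\}$ of diameter at least $s$ meets a given ball of radius $\kappa s$ has measure at most $C(\kappa)$.
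\end{lemma}

\begin{proof}
Let $I$ be a bounded part of this set, of measure $|I|$, and choose one such curve for each $\log t\in I$. Each curve crosses, from side to side, at least $cs$ white cells other than the source within distance $s$ of the ball. For such a cell $Q$, let $\ell_Q$ be the measure of the set of $\log t$ whose curve crosses $Q$. Let $\theta_Q(t)$ be the variation of $\arg X$ in $Q$ along that curve.

Suppose that a crossing has variation at most $\delta$, where $\delta$ is below a small constant. Its image is a circular arc of length at most $\delta t$ across the quadrilateral $X(Q)$. If its ends are on different sides, it lies within $C\delta t$ of a vertex. If they are on the same side, then $t$ is within $\delta t$ of the distance from $0$ to the line of that side. In both cases $\log t$ is within $C\delta$ of one of eight numbers depending only on $Q$. Taking $\delta=c\min(\ell_Q,1)$, we get
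$$\int_I\theta_Q\,d\log t\ge c\min(\ell_Q^2,\ell_Q).$$
By Lemma \ref{var}, $\sum_Q\min(\ell_Q^2,\ell_Q)\le C|I|$. There are $O(\kappa^2s^2)$ cells, so
$$cs|I|\le\sum_{\ell_Q>1}\ell_Q+\sum_{\ell_Q\le1}\ell_Q\le C|I|+C\kappa s|I|^{1/2}.$$
For large $s$ this gives $|I|\le C\kappa^2$.
\end{proof}

\begin{lemma}[Harnack inequality]\label{harnack}
There is a constant $R$ with the following properties.

{\rm(a)} If $x,y\in U$ are at distance at least $s\ge R$ from both $\partial$ and $w'$, and $|x-y|\le\kappa s$, then $|X(y)|\le C(\kappa)|X(x)|$.

{\rm(b)} Let $d(x)\ge R$ and $r\ge R$, and suppose $|x-w'|\ge Cr$. Then every black vertex $b$ with $|b-x|\le r$ satisfies $|F(b)|\le C(r)|E(b)|\,|X(x)|$.
\end{lemma}

\begin{proof}
(a) For generic $t$ between $|X(x)|$ and $|X(y)|$, some level curve separates $x$ from $y$. It meets the curve given by (Q2). Its diameter is at least $cs$, by (Q4) if it is a cross-cut and by Lemma \ref{var} if it is a loop. Apply Lemma \ref{area}.

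(b) By Lemma \ref{area} there is a generic $t$ with $|X(x)|<t\le C(r)|X(x)|$ for which all level curves meeting $B(x,Cr)$ have diameter less than $s_0$. Call a black vertex $v$ \emph{large} if $|F(v)|\ge C_0t|E(v)|$, where $C_0$ is a large constant. We may assume that $b$ is large. Then some level curve separates $b$ from $x$. It is a short cross-cut, because the source is far away. If $R$ is large, the small piece it cuts off does not contain $x$. So the component $V$ of $\{|X|>t\}$ containing $b$ has bounded diameter.

Let $\mathcal A$ be the set of large vertices in $V$. We claim that two large neighbors of a white vertex $w$ lie in the same component of $\{|X|>t\}$. If the image of the cell of $w$ has diameter below $C_0t/2$, then $|X|>t$ on the whole cell. Otherwise the image of its part in $U$ is a union of adjacent quarters of a quadrilateral of bounded shape, much larger than $t$. The disk of radius $t$ about $0$ cannot separate two points of this set of modulus at least $C_0t$. This proves the claim.

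It follows that $|K(F1_{\mathcal A})|\le Ct|E(b)|$ at every white vertex. The unweighted Kasteleyn matrix is invertible and has entries $0,\pm1$. So its columns indexed by $\mathcal A$ are independent, with a bound depending only on $|\mathcal A|$. This bound survives our small change of weights. Hence $|F(b)|\le Ct|E(b)|$.
\end{proof}

We increase $R$ when convenient. Chaining (a) along the curves of (Q2) gives an exponent $A_0$ such that
\be\label{poly}
|XY|(y)\le C\Big(\frac r{\min(d(x),d(y))}\Big)^{A_0}|XY|(x)
\ee
whenever $x,y\in B(p,r)$ have $d\ge R$ and the sources are at distance at least $Cr$ from $p\in\partial$.

\section{Behavior near the boundary}\label{boundary}

We now prove Lemma \ref{decay}. The flow $K(w,b)F(b)G(w)$ is divergence-free except at the two sources, where its divergences are opposite. By (Q3) the sources can be joined by a path far from the region considered. Off this path $u$ is single-valued, and we take $u=0$ on the outer face. We use three properties of $u$.

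\emph{Maximum principle.} The four flows around a face have negative product, by the Kasteleyn condition. At a local extremum of $u$ they would alternate in sign and have positive product. So from any face with $u>0$ there is a path along which $u$ increases, and which leaves the region considered.

\emph{Interior growth.} If $d(y)\ge R$, then for either sign
\be\label{grow}
\max_{|y'-y|\le d(y)/4}\pm\big(u(y')-u(y)\big)\ge c\,d(y)\,|XY|(y).
\ee
Indeed, normalize $|X(y)|=|Y(y)|=1$ and let $d(y)\to\infty$. By Lemmas \ref{harnack}(a) and \ref{compact}, the rescaled function $u-u(y)$ converges to a harmonic function with nonzero gradient at $y$.

\emph{Boundary bound.} If $d(x)\le r$, $|x-y|\le r$ and $d(y)\ge R$, then
\be\label{robin}
|u(x)|\le C(r)\,|XY|(y).
\ee
To see this, sum the flow along a short path from $x$ to the outer face, and apply Lemma \ref{harnack}(b) to $F$ and to $G$.

We also need a fact about harmonic functions.

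\begin{lemma}\label{liouville}
Let $D\subsetneq\C$ be simply connected, and let $\rho$ be the distance to $\partial D$. No harmonic function $v$ on $D$ satisfies both $v\ge c\log(1/\rho)-C$ on $\{\rho\le1\}$ and $v\ge-C\log\rho-C$ on $\{\rho\ge1\}$.
\end{lemma}

\begin{proof}
Run Brownian motion from a fixed point until $\rho=\delta$ or until it has moved a distance $L$. By Beurling's estimate the second alternative has probability $O(L^{-1/2})$. Optional stopping, with $L\to\infty$, shows that $v\ge c\log(1/\delta)-C$ at the starting point. Now let $\delta\to0$.
\end{proof}

\begin{lemma}\label{holder}
There is $\beta\in(0,1)$ such that, for any ball $B(q,r)$ at distance at least $Cr$ from the sources,
$$|u(x)|\le C\,(d(x)/r)^\beta\max_{B(q,r)}|u|\qquad\text{for }x\in B(q,r/2).$$
\end{lemma}

\begin{proof}
Put $\sigma(x)=r-|x-q|$, and let $x$ maximize $|u|(\sigma/d)^\beta$ over the faces in the ball. It suffices to find $\beta$ and $c$ for which always $d(x)\ge c\,\sigma(x)$. If there are none, we get a sequence of examples with $\beta\to0$ and $d(x)/\sigma(x)\to0$. Normalize $u(x)=1$. For $y$ within a bounded multiple of $d(x)$ from $x$,
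\be\label{nearmax}
|u(y)|\le\big(d(y)/d(x)\big)^\beta\,(1+o(\beta)).
\ee

\emph{Case 1: $d(x)\to\infty$.} By \eqref{grow} and \eqref{nearmax}, $d(x)|XY|(x)\le C\beta$. Rescale by $d(x)$ around $x$. Along a subsequence the domains converge to a simply connected domain $D\ne\C$. The limiting complex structure is constant, since $\eps d(x)\to0$. By Lemmas \ref{harnack}(a) and \ref{compact}, the functions $(1-u)/\beta$ converge to a harmonic function $v$ on $D$. By \eqref{nearmax}, $v\ge\log(1/\rho)$. After a linear change of coordinates this contradicts Lemma \ref{liouville}.

\emph{Case 2: $d(x)$ is bounded.} Then $|u|\le1+o(1)$ on $B(x,L)$ for some $L\to\infty$. Follow a path from $x$ along which $u$ increases, until it leaves $B(x,L/2)$. This path stays in $\{d<R\}$. Indeed, at its first face with $d\ge R$, the bounds \eqref{robin} and \eqref{grow} would give a nearby face with $u\ge1+c$.

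Project the path to nearest points of $\partial$. By (B1), there is an arc of $\partial$ of diameter at least $cL$, all of whose points are within bounded distance of the path. By (B1) again, there are a point $p'$ of this arc and $\ell\to\infty$ such that the arc contains $\partial\cap B(p',3\ell^4)$, and $B(p',3\ell^4)\subset B(x,L)$.

Put $\psi=\log|XY|$. Since $u\ge1$ on the path, \eqref{robin} bounds $\psi$ below near $\partial$, and Lemma \ref{harnack}(a) carries this bound inwards. An upper bound follows from \eqref{grow}. Thus on the faces of $B(p',\ell^4)$ with $d\ge R$,
\be\label{psi}
-C-C\log d\le\psi\le C-\log d .
\ee
Among these faces, restricted to $d\le\ell$, let $y$ minimize
$$\psi(y)+\tfrac12\log d(y)+|y-p'|/\ell^2 .$$
By (Q1) and \eqref{psi} the minimum tends to $-\infty$. By \eqref{psi} again, $d(y)\to\infty$ and $|y-p'|=O(\ell^2\log\ell)$.

Rescale by $d(y)$ around $y$. The functions $\psi-\psi(y)$ converge along a subsequence to a harmonic function $v$, the logarithm of the modulus of a nowhere zero holomorphic function. Minimality gives $v\ge\frac12\log(1/\rho)$ where $\rho\le1$. From a point with $\rho\ge1$, move straight towards the boundary until $\rho=1$, and apply Lemma \ref{harnack}(a) along the way. This gives $v\ge-C\log\rho-C$. Again Lemma \ref{liouville} is contradicted.
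\end{proof}

\noindent{\bf Proof of Lemma \ref{decay}.}
Put $m_0=r|XY|(x_0)$. For bounded $r$ the lemma follows from Lemma \ref{harnack}(b), so let $r$ be large. Put $\sigma(x)=2r-|x-p|$. Let $H$ be the maximum of $|u|(\sigma/r)^{A_0}$ over $B(p,2r)$, attained at $x$. We show that $H\le Cm_0$.

On $B(x,\sigma(x)/2)$ we have $|u|\le2^{A_0}|u(x)|$. So Lemma \ref{holder} forces $d(x)\ge c\,\sigma(x)$. If $d(x)<R$, then $H\le Cm_0$ by \eqref{robin} and \eqref{poly}.

Otherwise fix a small $\delta$ and choose a face $x'\in B(p,r/2)$ with $d(x')$ comparable to $\delta r$. Sum $du$ from $x$ to $x'$ along a curve given by (Q2), using \eqref{poly}. This gives $H\le C|u(x')|+C(\delta)m_0$. Lemma \ref{holder} gives $|u(x')|\le C\delta^\beta H$. For small $\delta$ we conclude that $H\le Cm_0$.

Lemma \ref{holder} now gives the stated bound on $u$, throughout $B(p,3r/4)$. By \eqref{grow} it implies $|XY|\le C(d/r)^{\beta-1}|XY|(x_0)$ where $d\ge R$. Since $|E(b)E^*(w)|$ is bounded for adjacent vertices, this bounds $|F(b)G(w)|$ there. For the remaining edges use Lemma \ref{harnack}(b).
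\hfill$\square$

\section{The limit of $K^{-1}$}\label{limitK}

\noindent{\bf Proof of Lemma \ref{Klimit}.}
\emph{Compactness.} Let $\eps w\to y\in\Omega$, and let $H$ be the value of $|X_w|$ at a fixed point other than $y$. By Lemmas \ref{harnack}(a) and \ref{compact}, $X_w/H$ converges along a subsequence to a nowhere zero holomorphic function on $\Omega\setminus\{y\}$. This function has at most power growth at $y$. By Lemma \ref{signs} its winding number around $y$ is $-1$, so it has a simple pole there.

The second form in \eqref{forms} sums to $iE^*(w)$ along any dual contour around $w$. So the residue in the coordinate $z$ is $\lim\eps E^*(w)/(\pi H)$. This is finite and nonzero, so $H$ is comparable to $\eps|E^*(w)|$.

By \eqref{fpm}, for corners $w$ of $y$ and $b$ of $x$,
$$X_w(x)=\frac\eps\pi\big(E^*(w)f_++\ol{E^*(w)}f_-\big),\qquad Y_b(y)=\frac\eps\pi\big(E(b)f_++\ol{E(b)}\,\ol{f_-}\big),$$
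with $f_\pm=f_\pm(x,y)$. The values of $E^*$ at the two white corners of a face are uniformly independent over $\R$, and likewise for $E$. Hence $f_\pm$ are locally bounded off the diagonal. By Lemma \ref{compact} they are equicontinuous in each variable, so they converge along a subsequence. In the limit, $f_+$ and $f_-$ are holomorphic in $x$, and $f_+$ and $\ol{f_-}$ are holomorphic in $y$. The function $f_+$ has a simple pole of residue $1$ at $x=y$, and $f_-$ has none.

\emph{The boundary condition.} Fix distinct $y,\xi\in\Omega$. Apply Lemma \ref{decay} to sources at $y$ and $\xi$, and take real linear combinations. For all $\mu,\nu\in\C$, the differential
$$\Big(\mu f_+(x,y)+\ol\mu f_-(x,y)\Big)\Big(\nu f_+(\xi,x)+\ol\nu\,\ol{f_-(\xi,x)}\Big)\,dz(x)$$
has, near $\partial\Omega$, a primitive whose imaginary part tends to zero at the boundary. By Schwarz reflection it extends to a rational differential in $t=\phi(x)$, real on the real line.

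Write $t_1=\phi(y)$ and $t_2=\phi(\xi)$. The coefficient of $\mu\nu$ is continued into the lower half-plane by the reflection of the coefficient of $\ol\mu\,\ol\nu$, which has no pole. So its only poles are $t_1$ and $t_2$. Similarly, the coefficient of $\ol\mu\nu$ has poles only at $t_2$ and $\ol{t_1}$. The residues give
\begin{align*}
f_+(x,y)f_+(\xi,x)&=f_+(\xi,y)\,\frac{(t_2-t_1)\,\phi'(x)}{(t-t_1)(t_2-t)},\\
f_-(x,y)f_+(\xi,x)&=f_-(\xi,y)\,\frac{(t_2-\ol{t_1})\,\phi'(x)}{(t-\ol{t_1})(t_2-t)},\\
f_-(x,y)\ol{f_-(\xi,x)}&=\ol{f_+(\xi,y)}\,\frac{(\ol{t_2}-\ol{t_1})\,\phi'(x)}{(t-\ol{t_1})(\ol{t_2}-t)} .
\end{align*}
The third identity is the reflection of the first.

Put $g(x,y)=f_+(x,y)(\phi(x)-\phi(y))/\phi'(y)$. Then $g(y,y)=1$, and the first identity reads $g(\xi,x)g(x,y)=g(\xi,y)$. So $g(x,y)=\Lambda(x)/\Lambda(y)$ for a nowhere zero holomorphic function $\Lambda$.

The second identity now says that $f_-(x,y)(\phi(x)-\ol{\phi(y)})/\Lambda(x)$ does not depend on $x$. Write it as $\ol{\chi(y)\phi'(y)/\Lambda(y)}$. The third identity becomes $\chi(x)\ol{\chi(y)}=1$, so $\chi$ is a constant of modulus one. Multiplying $\Lambda$ by a constant phase makes $\chi=1$.
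\hfill$\square$

\end{document}
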